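\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\Rhat}{\widehat{\mathbb R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\UV}{\mathrm{UV}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Mark}{\operatorname{Mark}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

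\title{Near-Optimal Binary Search Trees\\from Calibrated Pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
There is a deterministic online binary search tree algorithm on \(n\) keys whose cost on every access sequence is at most \(2^{O(\log^*n)}(\OPT+n)\). This improves the competitive ratio \(O(\log\log n)\) of tango trees. The algorithm follows a path in universal Teichm\"uller space, measured in the tangent norm dual to the hyperbolic supremum norm, and pinches one geodesic at each expensive access. The energy of the welding between this path and an optimal execution calibrates the norm. A determinant identity shows that pinching lowers the energy by a nonnegative deficit, up to a small error. When the deficit is small, distant parts of the welded disk are in close contact, and each contact can be used only \(O(\log^*n)\) times. A mass transport argument then converts a path of length \(L\) into \(2^{O(\log^*L)}L\) rotations.
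\end{abstract}

\section{Introduction}\label{sec:intro}

The dynamic optimality problem of Sleator and Tarjan \cite{ST} asks how closely an online binary search tree can match the best tree that knows all requests in advance. In 2004, Demaine, Harmon, Iacono and P\u atra\c scu obtained the competitive ratio \(O(\log\log n)\) \cite{DHIP}. To our knowledge, it has been open since then whether any online algorithm has ratio \(o(\log\log n)\); see \cite{Iacono,CCS}. We answer this question affirmatively. The ratio we obtain grows more slowly than every fixed iterate of the logarithm. It is not constant, so the dynamic optimality conjecture itself is not proved here.

The method comes from Teichm\"uller theory. Li \cite{Li} studies the tangent norm dual to the hyperbolic supremum norm of quadratic differentials as a cost. That cost is generated by deformations concentrated at points, bounded differentials calibrate it, and a nonnegative deficit describes the cases of near equality. A rotation in a search tree is also a concentrated deformation of bounded cost. Every function with a bounded Schwarzian as its differential is therefore a potential that an offline tree can change only slowly.

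We use the welding energy as this potential and compute its deficit under pinching. Two further steps are needed: an analysis of near equality, and a way to return from conformal deformations to rotations. Each of them loses a factor \(2^{O(\log^*n)}\).

\subsection{Main results}

We use the cost model of \cite{ST}. A binary search tree holds the keys \(1,\dots,n\). An access to \(x\) costs one plus the depth of \(x\), and rotations between accesses cost one each. An algorithm is online if its rotations depend only on the requests already received. The computation that chooses them is not charged. We write \(\OPT\) for the least cost of serving the given sequence from any initial tree.

\paragraph{The competitive ratio.}
There is a deterministic online algorithm whose cost, from every initial tree and on every sequence, is at most
\begin{equation}\label{eq:main}
2^{O(\log^*n)}\,(\OPT+n).
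\end{equation}
The additive term can be dropped for sequences of length at least \(n\). The bound also holds when every rotation must be reached by a pointer starting at the root (Theorem~\ref{thm:main} and Remark~\ref{rem:pointer}).

\paragraph{Pinching and its deficit.}
The algorithm places the keys on the real line by a diffeomorphism \(X\). A request has a length \(\ell\), which is essentially the logarithm of the ratio between the space taken by all keys and the space taken by the requested key. If \(\ell\) is large, the algorithm applies a smoothed power map centered at that key. An optimal execution is encoded by a second diffeomorphism \(Y\). The welding energy \(I(X,Y)\ge0\) changes by \(O(1)\) for each offline rotation, while the power map gives
\[
I_{\mathrm{before}}-I_{\mathrm{after}}\ge12\cD-C\varepsilon\ell .
\]
Here \(\varepsilon\) is a small parameter of the algorithm, and \(\cD\ge0\) is an explicit expression in Grunsky coefficients (Theorem~\ref{thm:deficit}). A second potential pays for the requests with small \(\cD/\ell\). Together they bound the sum of the request lengths by the quantity in \eqref{eq:main} (Proposition~\ref{prop:contacts} and Theorem~\ref{thm:lengths}).

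\paragraph{From paths to rotations.}
Along any path of length \(L\), a tree can be kept balanced with respect to \(X\), online, with \(2^{O(\log^*L)}L\) rotations (Theorem~\ref{thm:rounding}). The difficulty is that the length is M\"obius invariant, whereas balance depends on the position of \(\infty\). The main step bounds the total turning of the direction to \(\infty\) over the hyperbolic plane (Proposition~\ref{prop:turning}).

\subsection{Relation to earlier work}

The ratio \(O(\log\log n)\) is attained by tango trees \cite{DHIP} and by later variants \cite{WDS,BDDF}. Their analyses compare the algorithm with the alternation bound of Wilber \cite{Wilber}. Lecomte--Weinstein \cite{LW} and Chalermsook--Chuzhoy--Saranurak \cite{CCS} showed that this bound can lie below \(\OPT\) by a factor close to \(\log\log n\), so a different lower bound is required. Blum--Chawla--Kalai \cite{BCK} obtain a constant ratio when the online rotations are free. Sleator--Tarjan--Thurston \cite{STT} first used hyperbolic geometry to bound numbers of rotations from below, and the welding energy takes the place of their volume.

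The norm belongs to the \(L^p\) family of Bridgeman--Bromberg--Vargas Pallete \cite{BBV}. From Li \cite{Li} we take its interpretation as the cost of localized deformations and of pinching, and the plan of calibrating first and then reading the geometry from the deficit. Li works on closed surfaces. We work on the disk and prove the estimates needed there. The welding energy is the universal Liouville action of Takhtajan--Teo \cite{TT}, which Wang identified with the Loewner energy \cite{Wang}. Combining a variation formula of this type with Nehari's inequality follows Schlenker's treatment of renormalized volume \cite{Schlenker}. Our determinant computation is a genus-zero case of the sewing method in \cite{Yamada,MT}.

The rounding uses weight-balanced trees with slack, as in Blum--Mehlhorn \cite{BM}, and the mass transport principle in the hyperbolic plane \cite{BS}. Lemma~\ref{lem:mark} adapts the recursion for the private interior point problem of Beimel--Nissim--Stemmer \cite{BNS} and Bun--Nissim--Stemmer--Vadhan \cite{BNSV}.

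\subsection{Organization}

Section~\ref{sec:cost} introduces the cost and its calibration. Section~\ref{sec:pinching} defines the online and offline paths. Section~\ref{sec:deficit} computes the deficit and analyzes near equality. Section~\ref{sec:contacts} bounds the total request length. Section~\ref{sec:rounding} constructs the trees and proves \eqref{eq:main}.

\section{The \texorpdfstring{\(L^1\)}{L1} cost and its calibration}\label{sec:cost}

This section collects the conformal estimates. The letters \(c,C\) denote positive absolute constants that may change from line to line. The half-planes \(\HH\) and \(\HH^*\) carry the density \(\rho(z)=1/|\im z|\), the area \(dA=\rho^2d^2z\), and the distance \(d\). Points in different half-planes are at infinite distance. We write \(S\) for the Schwarzian derivative. For the theorems of Koebe, Nehari and Grunsky, and for the area theorem, see \cite{Pommerenke}.

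\subsection{Configurations and paths}

A \emph{configuration} is a smooth increasing diffeomorphism of \(\R\) that agrees with a single affine map outside a compact set. It extends to a smooth diffeomorphism of \(\Rhat=\R\cup\{\infty\}\). A \emph{path} is a piecewise smooth family \(X_t\) of configurations, together with smooth vector fields \(V_t\) on the closed disk \(\HH\cup\Rhat\) that extend the velocities \(v_t=\dot X_t\circ X_t^{-1}\). Its length is
\[
L=\int\|\mu_t\|_1\,dt,\qquad
\mu_t=\bar\partial V_t,\qquad
\|\mu\|_1=\int_\HH|\mu|\,dA .
\]
Length is unchanged when the path is composed on the left with a fixed affine map. For a holomorphic quadratic differential \(\varphi\),
\begin{equation}\label{eq:duality}
\Bigl|\int_\HH\mu\varphi\,d^2z\Bigr|\le\|\mu\|_1\,\sup_\HH\rho^{-2}|\varphi| .
\end{equation}

If \(v\) has compact support, then \(v(x)+iyv'(x)-\frac12y^2v''(x)\), cut off for large \(y\), is an extension with compactly supported \(\mu=O(y^2)\). Affine fields extend holomorphically. Hence linear interpolation joins the identity to any given configuration by a path of finite length.

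\subsection{The welding energy}

Given configurations \(X,Y\), glue \(\HH\) to \(\HH^*\) by \(h=Y\circ X^{-1}\). The result is a Riemann sphere \(\Sigma\). Let \(f:\Sigma\to\Chat\) be conformal, and let \(I(X,Y)\) be the Loewner energy of the image of the seam. We use only the following known properties; see \cite[Ch.~2, Theorem~3.8]{TT} and \cite{Wang}, and \cite{SW} for the normalization.

\begin{theorem}[Takhtajan--Teo, Wang]\label{thm:TT}
The energy \(I(X,Y)\) is finite and nonnegative, and \(I(X,X)=0\). Along a path \(X_t\) with \(Y\) fixed,
\begin{equation}\label{eq:variation}
\frac{d}{dt}I(X_t,Y)=\frac4\pi\re\int_\HH\mu_t\,Sf\,d^2z .
\end{equation}
The same formula holds along a path \(Y_t\), with the fields reflected into \(\HH^*\).
\end{theorem}

Nehari's inequality \(|Sf|\le\frac32\rho^2\) and \eqref{eq:duality} give the calibration
\begin{equation}\label{eq:calibration}
|dI/dt|\le\tfrac6\pi\|\mu_t\|_1 .
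\end{equation}

\subsection{Kernel estimates}

For a conformal embedding \(f\) into \(\Chat\), put
\[
B_f(z,w)=\frac{f'(z)f'(w)}{(f(z)-f(w))^2}.
\]
This bidifferential is unchanged by M\"obius transformations of the image. Its regular part on the diagonal is \(Sf/6\). On \(\Sigma\) we write \(B=B_f\) and
\[
\kappa(z,w)=\frac{|B(z,w)|}{\rho(z)\rho(w)} .
\]

\begin{lemma}[Mass and variation of the kernel]\label{lem:kernel}
Let \(r,\alpha>0\).
\begin{enumerate}
\item[(a)] For every \(\zeta\in\HH\cup\HH^*\), we have \(\int_{d(z,\zeta)\ge r}\kappa(z,\zeta)^2\,dA(z)\le C_r\).
\item[(b)] Let \(X\) or \(Y\) move with coefficient \(\mu\). Let \(\cP\subset\HH^2\) consist of pairs with \(d(z,w)\ge1\) and \(\kappa(z,w)\ge\alpha\), both points being at distance at least \(r\) from the support of \(\mu\). In holomorphic coordinates carried by the flow,
\[
\iint_\cP|\partial_t\log B|\,dA\,dA\le C_{r,\alpha}\|\mu\|_1 .
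\]
\end{enumerate}
\end{lemma}

\begin{proof}
The integral in (a) is the Euclidean area of the image of \(\{d(z,\zeta)\ge r\}\) under \(z\mapsto f'(\zeta)\rho(\zeta)^{-1}/(f(z)-f(\zeta))\). By Koebe's theorem this image has diameter at most \(C_r\).

For (b), the sphere moves by the field \(-\frac1\pi\int(f_*\mu)(\zeta)(\zeta-z)^{-1}d^2\zeta\), modulo M\"obius fields. Differentiating \(B\) gives
\[
\partial_tB(z,w)=-\frac1\pi\int\mu(\zeta)B(z,\zeta)B(w,\zeta)\,d^2\zeta .
\]
On \(\cP\) it follows that
\[
|\partial_t\log B|\le\alpha^{-1}\int|\mu(\zeta)|\bigl(\kappa(z,\zeta)^2+\kappa(w,\zeta)^2\bigr)\,dA(\zeta).
\]
By (a), each section of \(\cP\) has area at most \(C\alpha^{-2}\). Integrate over \(\cP\) and apply (a) again.
\end{proof}

\begin{lemma}[Comparison of embeddings]\label{lem:comparison}
Let \(P\) be conformally a disk and let \(E\subset P\). Suppose that some \(u\in H^1_0(P)\) equals one on \(E\) and has Dirichlet integral \(\mathcal E\). For any conformal embeddings \(f_1,f_2:P\to\Chat\),
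\[
\int_E|Sf_1-Sf_2|+\int_E\int_P|B_{f_1}-B_{f_2}|^2
+\int_{f_1(E)}\int_{\Chat\setminus f_1(P)}\frac{d^2\zeta\,d^2z}{|z-\zeta|^4}\le C\mathcal E .
\]
\end{lemma}

\begin{proof}
Let \(\rho_P\) be the hyperbolic density of \(P\), and let \(f_0\) be a Riemann map. Nehari's inequality gives \(|Sf_i-Sf_0|\le\frac32\rho_P^2\). The area theorem gives, for each \(z\in P\),
\[
\int_P|B_{f_i}-B_{f_0}|^2(z,w)\,d^2w
+\int_{\Chat\setminus f_i(P)}\frac{|f_i'(z)|^2\,d^2\zeta}{|f_i(z)-\zeta|^4}=\frac\pi4\rho_P(z)^2 .
\]
Each of the three terms is therefore at most \(C\int_E\rho_P^2\). The bottom of the spectrum of the hyperbolic plane is \(1/4\), so \(\int_E\rho_P^2\le\int_Pu^2\rho_P^2\le4\mathcal E\).
\end{proof}

\section{Online pinching and the offline path}\label{sec:pinching}

Until the proof of Theorem~\ref{thm:main}, we consider a sequence of at most \(n\) requests. A small parameter \(\varepsilon\), depending only on \(n\), is fixed in \eqref{eq:parameters}.

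\subsection{Windows and boxes}

Each key \(k\) has a \emph{window} \(J_k=(k-r_k,k+r_k)\), and there is an outer radius \(R\). Initially \(r_k=1/4\) and \(R=n+1\). Windows only shrink, and \(R\) only grows.

Given a search tree \(T\), assign the box \([-1,1]\) to its root. Divide the box of each node into seven equal intervals. The second and sixth are the boxes of its children, and the fourth is its \emph{key box}. A configuration \(Y\) \emph{represents} \(T\) if it maps each \(J_k\) affinely onto the interior of the key box of \(k\), and \(Y(u)=2u/R\) for \(|u|\ge R\).

Fix a tree \(T_0\) and a configuration \(X_0\) that represents it. Key boxes and the gaps between them have length at least \(7^{-n}\), so we may assume \(|\log X_0'|\le Cn\). The online configuration starts at \(X_0\) and satisfies, between requests,
\begin{equation}\label{eq:invariant}
SX\ge0\ \text{ on every }J_k,\qquad X\ \text{ is affine outside }[-R,R].
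\end{equation}

\subsection{The pinching round}

Suppose that \(x\) is requested. In describing the response, we use the affine coordinate on the target in which \(X(x)=0\) and \(X'(x)=13/r_x\). By \eqref{eq:invariant}, the positive function \((X')^{-1/2}\) is concave on \(J_x\). Hence
\begin{equation}\label{eq:distortion}
\tfrac49X'(x)\le X'(u)\le4X'(x)\qquad\text{for }|u-x|\le r_x/2 .
\end{equation}
In particular, the image of this half window contains \([-e,e]\). The \emph{length of the request} is
\[
\ell=1+\log\bigl(X(R)-X(-R)\bigr).
\]
If \(\ell<\varepsilon^{-3}\), nothing changes. Otherwise we perform the following \emph{round}.

Let \(\chi\) equal one on \([-1,\ell+1]\) and vanish outside \([-2,\ell+2]\), with a fixed smooth monotone profile on the two remaining intervals. For \(\pi\le W\le W_1:=\varepsilon\ell\), define
\begin{equation}\label{eq:round}
F_W(\pm e^\sigma)=\pm e^{a_W(\sigma)},\qquad
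a_W'(\sigma)=(\pi/W)^{\chi(\sigma)},\qquad
a_W(\sigma)=\sigma\ \text{ for }\sigma\le-2 .
\end{equation}
The configuration moves along \(F_W\circ X\) as \(W\) goes from \(\pi\) to \(W_1\). Afterwards \(r_x\) is divided by \(400\), and \(R\) is multiplied by \(42\).

On \([-1,\ell+1]\) the function \(a_W\) is affine with slope \(\pi/W\). We give \(\HH\) the \emph{flat coordinate} \(w=(W/\pi)\log z+\mathrm{const}\), choosing the real constant so that \(F_W(e^\sigma)\) has coordinate \(\sigma\) on this interval. Then \(\HH\) is the strip \(0<\im w<W\), and \(F_W(-e^\sigma)\) has coordinate \(\sigma+iW\). Thus the round widens a rectangle and leaves the parametrizations of its two horizontal sides unchanged.

\begin{lemma}[Cost of a round]\label{lem:round}
A round preserves \eqref{eq:invariant}, and every request has \(\ell\le\ell_{\max}:=e^{Cn}\). The fields can be chosen so that \(\mu=\mu^0+\mu^1\), with the following properties in the flat coordinate.
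\begin{enumerate}
\item[(a)] The part \(\mu^1\) vanishes for \(-1<\re w<\ell+1\), and \(\|\mu^1\|_1\le C\).
\item[(b)] The part \(\mu^0\) is supported in \([-1,\ell+1]\times[W/4,3W/4]\). There it is a real function of \(\im w\), of size at most \(C/W\), with integral \(-1/2\) over each vertical segment.
\item[(c)] The flow fixes \(w\) on \([-1,\ell+1]\times(0,\pi/4)\). It fixes \(w-iW\) on the corresponding band along the upper side.
\end{enumerate}
The round has length at most \(C\ell\).
\end{lemma}

\begin{proof}
By \eqref{eq:distortion}, the new window of \(x\) is mapped into \([-e^{-2},e^{-2}]\), where \(F_W\) is the identity. The other windows are mapped into \(e\le|u|\le e^{\ell-1}\). There \(F_W\) is a power with exponent at most one, so \(SF_W\ge0\). For \(|u|\ge42R\) we have \(|X(u)|\ge e^{\ell+2}\), and \(F_W\) is linear in that range. This proves \eqref{eq:invariant}.

Let \(\Omega\) be the oscillation of \(\log X'\) plus \(\log(R/\min_kr_k)\). Then \(\ell\le\Omega+C\), and a round increases \(\Omega\) by at most \(C\ell\). There are at most \(n\) rounds, which gives the bound on \(\ell\).

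In the coordinate \(\log z=s+i\vartheta\), the velocity on both boundary lines is a function \(v(s)\) with
\[
v'(a_W(\sigma))=-\frac{\chi(\sigma)}W,\qquad
v''(a_W(\sigma))=-\frac{\chi'(\sigma)}W\Bigl(\frac W\pi\Bigr)^{\chi(\sigma)} .
\]
On each transition interval, \(W^{-1}(W/\pi)^\chi\) is monotone and bounded. So \(v''\) has size and total variation at most \(C\). Fix a smooth real function \(y(\vartheta)\) equal to \(\vartheta\) on \([0,\pi/4]\) and to \(\vartheta-\pi\) on \([3\pi/4,\pi]\). The extension \(V=v+iyv'-\frac12y^2v''\) has
\[
\mu=\tfrac12(1-y')(v'+iyv'')-\tfrac14y^2v''' .
\]
The area form is \(ds\,d\vartheta/\sin^2\vartheta\), and each transition interval has \(s\)-length at most one. This gives (a). Between the transitions, \(\mu=-(1-y')/(2W)\), and \(\int_0^\pi(1-y')\,d\vartheta=\pi\). This gives (b). On the two bands, \(V\) is the holomorphic extension of \(v\), which gives (c). Finally, \(\|\mu\|_1\le C\ell/W^2+C\), and we integrate in \(W\).
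\end{proof}

\subsection{Encoding an offline execution}

\begin{lemma}[Offline path]\label{lem:offline}
There is a path \(Y_t\) starting at \(X_0\), of length \(L_Y\le C(\OPT+n)\), that is stationary during the rounds and has the following property. At the start of each round, the welding \(h=Y\circ X^{-1}\) fixes zero. On \([-e,e]\), each of the two functions
\begin{equation}\label{eq:ends}
u\longmapsto h(u),\qquad u\longmapsto1/h(e^\ell/u)
\end{equation}
has derivative between \(c\) and \(C\), and this derivative varies by a factor of at most \(9\).
\end{lemma}

\begin{proof}
Rotate \(T_0\) into the initial tree of an optimal execution, using at most \(2n\) rotations. Follow that execution, but rotate each requested key to the root and back. This takes at most \(2\OPT+2n\) rotations. We make \(Y\) represent the current tree.

A rotation moves three subtree boxes and two key boxes, in order, within the interior of one box. It is realized by an affine copy of a fixed compactly supported diffeomorphism, or of its inverse, that is affine on these five boxes. This costs length \(C\).

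During a round, \(x\) is the root. After the round, compose \(Y\) with a fixed configuration that equals \(400u\) for \(|u|\le1/2800\), equals \(u\) for \(3/7\le|u|\le1\), and equals \(u/42\) for \(|u|\ge84\). This restores the representation for the new \(r_x\) and \(R\), again at length \(C\).

At the start of the round, \(Y(x)=0\) and \(Y'=1/(7r_x)\) on \(J_x\). So \eqref{eq:distortion} proves the claim about the first function. For \(|u|\ge e^{\ell-1}\), the map \(h\) agrees with the affine map that sends \(X([-R,R])\) onto \([-2,2]\). Thus \(h(u)=4e^{1-\ell}u+b\) with \(|b|\le2\). The second function is \(u/(4e+bu)\), and the claim follows.
\end{proof}

\section{The pinching deficit and near equality}\label{sec:deficit}

Fix a round. We close its rectangle into an annulus, for which the change of energy can be computed exactly. The offline tree enters only through Lemma~\ref{lem:offline}, which makes the error of this replacement small.

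\subsection{The annular model}

Put \(h_\pm(\sigma)=h(\pm e^\sigma)\) on \([-1,\ell+1]\), where \(h\) is the welding at the start of the round. For every \(W\), these maps attach the horizontal sides of the rectangle to \(\HH^*\). Let \(\Delta_\pm\subset\HH^*\) be the open Euclidean rectangle of height one below the image of \(h_\pm\). The two rectangles are disjoint, since \(h_-<0<h_+\).

Let \(\tau\) equal one on \([0,\ell]\) and decrease linearly to zero at \(-1\) and at \(\ell+1\). By Lemma~\ref{lem:offline}, \(|h_\pm|\le C\), and \(|h_\pm'|\ge c\) wherever \(\tau'\ne0\). Therefore
\begin{equation}\label{eq:test}
\tau\bigl(h_\pm^{-1}(\re\zeta)\bigr)\,(1-|\im\zeta|)
\quad\text{has Dirichlet integral at most \(C\) on }\Delta_\pm .
\end{equation}

Put \(\Lambda=\ell+3\), and extend \(h_\pm\) to smooth diffeomorphisms \(\R/\Lambda\Z\to\Rhat\). Use them to attach two separate copies of \(\HH^*\) to the annulus \((\R/\Lambda\Z)\times(0,W)\). Let \(\tilde f\) uniformize the resulting sphere. In the coordinate \(z=e^{2\pi iw/\Lambda}\), the annulus is
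\[
q<|z|<1,\qquad q=e^{-2\pi W/\Lambda}.
\]
Attaching only the first copy to the full disk \(|z|<1\) gives a univalent map \(f_+:\D\to\Chat\). Its Grunsky matrix \(G_+\) is defined by
\begin{equation}\label{eq:grunsky}
B_{f_+}(z,z')=\frac1{(z-z')^2}+\sum_{j,k\ge1}\sqrt{jk}\,(G_+)_{jk}\,z^{j-1}z'^{\,k-1}.
\end{equation}
Define \(G_-\) in the same way from the second copy, in the coordinate \(q/z\). Both matrices are symmetric and independent of \(W\), and both have norm at most one on \(\ell^2\). Put
\[
Q=\operatorname{diag}(q,q^2,\dots),\qquad
Z(W)=\sum_{m\ge1}\frac1m\tr(G_+QG_-Q)^m .
\]

\begin{lemma}[Sewing identity]\label{lem:sewing}
In the flat coordinate,
\[
\int_0^\Lambda S\tilde f(s+iW/2)\,ds=12\pi Z'(W)+\frac{2\pi^2}\Lambda .
\]
\end{lemma}

\begin{proof}
Suppose that a holomorphic form \(\sum_k\sqrt k\,(a_kz^{-k-1}+b_kz^{k-1})\,dz\), given just inside \(|z|=1\), extends over the first copy of \(\HH^*\). Cauchy's formula for its primitive, with the kernel \eqref{eq:grunsky}, gives \(b=G_+a\).

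Put \(e^+_k(z)=\sqrt k\,z^{k-1}\) and \(e^-_k(z)=\sqrt k\,q^kz^{-k-1}\). For fixed \(z'\) in the annulus, the form \(B_{\tilde f}(z,z')\,dz\) is exact. So we may write
\[
B_{\tilde f}(z,z')=(z-z')^{-2}+x^+\cdot e^+(z)+x^-\cdot e^-(z).
\]
Expansion near \(|z|=1\) gives \(x^+=G_+(e^+(z')+Qx^-)\). The symmetry \(z\mapsto q/z\) gives \(x^-=G_-(e^-(z')+Qx^+)\). With
\[
\mathbf G=\begin{pmatrix}G_+&0\\0&G_-\end{pmatrix},\qquad
\mathbf Q=\begin{pmatrix}0&Q\\Q&0\end{pmatrix},\qquad
\mathbf e=\begin{pmatrix}e^+\\e^-\end{pmatrix},
\]
the regular part of \(B_{\tilde f}\) is \(\mathbf e(z)^{\mathsf T}(1-\mathbf G\mathbf Q)^{-1}\mathbf G\,\mathbf e(z')\). On the diagonal, its coefficient of \(z^{-2}\) is
\[
\tr\bigl((q\partial_q\mathbf Q)(1-\mathbf G\mathbf Q)^{-1}\mathbf G\bigr)
=q\partial_q\sum_{m\ge1}\frac1m\tr(\mathbf G\mathbf Q)^m=q\partial_qZ .
\]
By the chain rule for the Schwarzian, the mean of \(S\tilde f\) in the flat coordinate is \((2\pi/\Lambda)^2(\frac12-6q\partial_qZ)\). Now use \(q\partial_q=-(\Lambda/2\pi)\partial_W\).
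\end{proof}

\subsection{The deficit}

Write \(G=G_+\), and let \(q_0\) be the value of \(q\) at \(W=\pi\). The \emph{deficit} of the round is
\begin{equation}\label{eq:deficit}
\cD=\sum_jq_0^{2j}\Bigl(1-\sum_k|G_{jk}|^2\Bigr)
+\frac12\sum_{j,k}(q_0^j-q_0^k)^2|G_{jk}|^2 .
\end{equation}
Every term is nonnegative.

\begin{theorem}[Energy released by pinching]\label{thm:deficit}
Every round satisfies
\[
I_{\mathrm{before}}-I_{\mathrm{after}}\ge12\cD-C\varepsilon\ell .
\]
\end{theorem}

\begin{proof}
In the flat coordinate, the differential in \eqref{eq:variation} is \(\varphi=Sf+\pi^2/(2W^2)\). By Nehari's inequality, \(|\varphi|\le C/W^2\) on the support of \(\mu^0\). Lemma~\ref{lem:round} and Cauchy's theorem give
\begin{equation}\label{eq:midline}
\frac{dI}{dW}=-\frac2\pi\re\int_0^\ell\varphi(s+iW/2)\,ds+O(1).
\end{equation}

Let \(P\) be the rectangle \((-1,\ell+1)\times(0,W)\) with \(\Delta_+\) and \(\Delta_-\) attached. It is a disk, and it is embedded both in \(\Sigma\) and in the model sphere. Extend the functions \eqref{eq:test} by \(\tau(\re w)\) on the rectangle. The result vanishes on \(\partial P\), equals one on \(E=[0,\ell]\times(0,W)\), and has Dirichlet integral at most \(CW\). Lemma~\ref{lem:comparison} gives \(\int_E|Sf-S\tilde f|\le CW\). The mean value inequality on disks of radius \(W/2\) yields
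\[
\int_W^{\ell-W}|Sf-S\tilde f|(s+iW/2)\,ds\le C .
\]
Both maps are univalent on every such disk, so both Schwarzians are \(O(W^{-2})\) on the midline. We may therefore replace \(f\) by \(\tilde f\), and \(\ell\) by \(\Lambda\), in \eqref{eq:midline}. Lemma~\ref{lem:sewing} then gives
\begin{equation}\label{eq:dI}
\frac{dI}{dW}=24\,\delta'(W)+O(1),\qquad
\delta(W):=\frac{\pi\Lambda}{24W}-\re Z(W).
\end{equation}

H\"older's inequality for Schatten norms gives \(|\tr(G_+QG_-Q)^m|\le\tr Q^{2m}\). Moreover,
\[
\sum_m\frac{\tr Q^{2m}}m=-\sum_k\log(1-q^{2k})
\le-\int_0^\infty\log\bigl(1-e^{-4\pi Wt/\Lambda}\bigr)\,dt=\frac{\pi\Lambda}{24W}.
\]
Hence \(\delta(W_1)\le C\ell/W_1=C/\varepsilon\). At \(W=\pi\), we keep only the term \(m=1\) of the difference and obtain
\[
\delta(\pi)\ge\tr Q^2-\re\tr(G_+QG_-Q).
\]
The last trace is at most the mean of the two squared Hilbert--Schmidt norms \(\|Q^{1/2}G_\pm Q^{1/2}\|_2^2\). By symmetry of \(G\), the first of these equals \(\tr Q^2-\cD\). The second is at most \(\tr Q^2\). Thus \(\delta(\pi)\ge\cD/2\). Integrate \eqref{eq:dI} and use \(W_1+1/\varepsilon\le2\varepsilon\ell\).
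\end{proof}

\subsection{Contacts forced by a small deficit}

Let \(E_+=[0,\ell]\times(0,\frac12]\). Let \(P_+\) be \((-1,\ell+1)\times(0,\frac34)\) with \(\Delta_+\) attached. It is embedded in \(\Sigma\) for every \(W\), and also in the sphere uniformized by \(f_+\). Extend \eqref{eq:test} by \(\tau(\re w)\) times a vertical cutoff. This shows that
\begin{equation}\label{eq:band}
\text{Lemma~\ref{lem:comparison} applies to \(E_+\subset P_+\) with }\mathcal E\le C\ell .
\end{equation}

The model case of vanishing deficit is \(f_+(z)=z+1/z\), which folds the boundary onto a slit. The next proposition shows that a small deficit always forces similar contacts.

\begin{proposition}[Near equality]\label{prop:contacts}
There are absolute constants \(c_0,C_0,\eta_0>0\) with the following property. Suppose that
\[
0<\eta\le\eta_0,\qquad \ell\ge e^{C_0/\eta},\qquad \cD\le e^{-C_0/\eta}\ell .
\]
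Then, at the start of the round, the pairs \(z,w\in[0,\ell]\times[\eta,2\eta]\) with
\[
|\re z-\re w|\ge1/\eta,\qquad \kappa(z,w)\ge c_0
\]
form a set of \(dA\times dA\) measure at least \(c_0\ell/\eta\).
\end{proposition}

\begin{proof}
In this proof, \(o(\cdot)\) refers to \(C_0\to\infty\), uniformly in all other data. Divide the flat coordinate by \(\eta\). The circumference becomes \(\Lambda'=\Lambda/\eta\), the frequencies are \(\xi_j=2\pi j/\Lambda'\), and \(q_0^j=e^{-\pi\xi_j/\eta}\). Write \(B^+=B_{f_+}\) in this coordinate, and put
\[
b(z,w)=B^+(z,w)-\frac{(\pi/\Lambda')^2}{\sin^2(\pi(z-w)/\Lambda')}
=-\frac{2\pi}{\Lambda'}\sum_{j,k}\sqrt{\xi_j\xi_k}\,G_{jk}\,e^{i(\xi_jz+\xi_kw)} .
\]
We write \(\|\cdot\|\) for the \(L^2\) norm on the torus \(\im z=\im w=1\). Since \(G\) is a contraction, \(b\) and its derivatives are bounded at heights at least one. For the same reason, \(b(z,\cdot)\) has bounded \(L^2\) norm on the circle \(\im w=1\) whenever \(\im z\ge1\).

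Put \(\lambda=\eta e^{-C_0/(4\eta)}\). For each fixed \(M\), formula \eqref{eq:deficit} gives
\[
\sum_{\xi_j\le M}\Bigl(1-\sum_{k:\,|\xi_k-\xi_j|\le\lambda}|G_{jk}|^2\Bigr)
\le Ce^{2\pi M/\eta}e^{C_0/(2\eta)}\cD=o(\Lambda').
\]
In Parseval's identity, the rows with \(\xi_j>M\) contribute a fraction of \(\Lambda'\) that tends to zero as \(M\to\infty\). So \(b\) differs by \(o(\sqrt{\Lambda'})\) from its part with \(|\xi_j-\xi_k|\le\lambda\). The same holds for its derivatives of order at most two. It follows that
\begin{equation}\label{eq:parseval}
\|b\|^2\le C\Lambda',\qquad
\|b_z\|^2\ge c\Lambda',\qquad
\|b_z-b_w\|+\|b_{zz}-b_{zw}\|=o(\sqrt{\Lambda'}).
\end{equation}

Call a pair \emph{near} if its horizontal distance on the circle is at most \(C_0/\eta^2\). Along each closed line \((z+t,w-t)\), the truncated series is a trigonometric polynomial with frequencies at most \(\lambda\). Its squared supremum is at most \(C(\lambda+1/\Lambda')\) times its squared \(L^2\) norm. Hence \(b\) and its derivatives of order at most two have norm \(o(\sqrt{\Lambda'})\) on the near pairs. By the trace inequality, \(Sf_+(z)=6b(z,z)+2\pi^2/\Lambda'^2\) has \(L^2\) norm \(o(\sqrt{\Lambda'})\) on the circle \(\im z=1\).

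Let \(p=\partial_z\log B^+\). Direct differentiation gives \(p_z=Sf_+(z)+p^2/2\) and \(p_w=-2B^+\). Consequently,
\begin{equation}\label{eq:ode}
B^+_{zz}+6(B^+)^2=-2Sf_+(z)\,B^++3(\partial_z-p)(B^+_z-B^+_w).
\end{equation}
Away from the near pairs, \(|p|\le4\), by Koebe's estimate for \(1/(f_+-f_+(w))\) on the unit disk about \(z\). In the same region, \(B^+-b\) and its derivatives have norm \(o(\sqrt{\Lambda'})\). Thus \eqref{eq:parseval} and \eqref{eq:ode} give \(\|b_{zz}+6b^2\|=o(\sqrt{\Lambda'})\). Pair with \(\bar b\) and integrate by parts:
\[
c\Lambda'\le\|b_z\|^2\le6\iint|b|^3+o(\Lambda').
\]
Recall that \(b\) is bounded and \(\|b\|^2\le C\Lambda'\). For large \(C_0\), it follows that \(|B^+|\ge c\) on a set of pairs of measure \(c\Lambda'\), none of them near. By the derivative bounds, this persists with a smaller \(c\) when the two heights vary in \([1,1+c]\).

We discard the pairs that have a point outside \(E_+\). By the bound on \(b(z,\cdot)\), they have measure at most \(C/\eta\). By \eqref{eq:band}, we also have \(\iint_{E_+^2}|B-B^+|^2\le C\ell\). Both quantities are small compared with \(\Lambda'\ge\ell/\eta\) if \(\eta_0\) is small. So \(|B|\ge c\) on a set of the required pairs of measure \(c\ell/\eta\). In the rescaled coordinate, the hyperbolic density at these heights lies between \(c\) and \(C\).
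\end{proof}

\section{The contact potential and the total request length}\label{sec:contacts}

Pinching replaces the distance between the two points of a contact by roughly its logarithm. We give each contact one unit of potential for each time this can still happen.

\subsection{Contacts and their ranks}

Call \(z\in\HH\) \emph{tame} if the derivative of the welding varies by a factor of at most \(20\) on the interval of radius \(M\im z\) about \(\re z\).

\begin{lemma}[Tame points have no contacts]\label{lem:tame}
For suitable absolute constants \(M\) and \(k_0\), if \(z\) is tame and \(d(z,w)\ge k_0\), where \(w\in\HH\), then \(\kappa(z,w)<c_0/2\).
\end{lemma}

\begin{proof}
Suppose that \(\kappa(z,w)\ge c_0/2\). By Koebe's theorem, the images of the unit balls about \(z\) and \(w\) contain round disks at bounded inversive distance. So every function on \(\Sigma\) that equals one on one ball and zero on the other has Dirichlet integral at least \(c\).

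If \(|w-\re z|\ge\frac M2\im z\), the balls are separated by the half annulus about \(\re z\) with radii \(e\im z\) and \(\frac M{2e}\im z\). Otherwise \(\im w\le\im z/M\), provided \(k_0\) is large in terms of \(M\). Then we use the half annulus about \(\re w\) with radii \(e\im w\) and \(\im z/e\). In both cases, a logarithmic cutoff has Dirichlet integral at most \(C/\log M\), and it is supported above the tame interval. Transfer it to \(\HH^*\) by the map \(a+ib\mapsto h(a)-ih'(\re z)b\), which has bounded dilatation there. For large \(M\) this is a contradiction.
\end{proof}

A \emph{contact} is a pair \((z,w)\in\HH^2\) with \(d(z,w)\ge k_0\) and \(\kappa(z,w)\ge c_0/2\). By Lemma~\ref{lem:kernel}(a), the points in contact with a given point form a set of area at most \(C\).

Consider two points of \([0,\ell]\times[\eta,2\eta]\) at horizontal distance \(k\ge1/\eta\). In the strip of width \(\pi\), their distance is at least \(k\). In the strip of width \(W_1\), join them by a path through height \(\min\{k,W_1/2\}\). This bounds their distance by \(C\log k+Ck/W_1\). Since \(k\le\ell\) and \(W_1=\varepsilon\ell\ge\varepsilon^{-2}\), that distance is at most
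\begin{equation}\label{eq:psi}
\psi(k):=C_1\bigl(\log k+\min\{1/\varepsilon,\ \varepsilon^2k\}\bigr),
\end{equation}
where \(C_1\) is absolute. We enlarge \(k_0\) and take \(\varepsilon\) small, so that \(\psi(k)\le k/2\) for \(k\ge k_0\).

Let \(\rk(k)\) be the number of iterations of \(\psi\) needed to bring \(\min\{k,\ell_{\max}\}\) below \(k_0\). This function is nondecreasing. We have \(\psi(k)\le2C_1\log k\) both when \(\log k\ge1/\varepsilon\) and when \(k_0\le k\le2C_1/\varepsilon\). In the remaining range, one iteration leads to \(k\le2C_1/\varepsilon\). Hence, uniformly in \(\varepsilon\),
\[
\rk\le N:=C(1+\log^*n).
\]
With a sufficiently small absolute constant \(c_1\), we now fix
\begin{equation}\label{eq:parameters}
\eta=c_1/N,\qquad \varepsilon=e^{-2C_0/\eta}=2^{-O(\log^*n)} .
\end{equation}

Let \(\Theta\) be a fixed smooth nondecreasing function that equals zero on \([0,c_0/2]\) and one on \([c_0,\infty)\). The \emph{contact potential} is
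\[
\Psi(X,Y)=\iint_{\HH^2}\Theta(\kappa(z,w))\,\rk(d(z,w))\,dA(z)\,dA(w).
\]
It is nonnegative, and \(\Psi(X_0,X_0)=0\) by Lemma~\ref{lem:tame}.

\begin{proposition}[Change of the contact potential]\label{prop:psi}
A motion of \(Y\) increases \(\Psi\) by at most \(CN\) times its length. A round increases \(\Psi\) by at most \(CN\ell\). A round with \(\cD\le\sqrt\varepsilon\,\ell\) decreases \(\Psi\) by at least \(\ell\).
\end{proposition}

\begin{proof}
A motion of \(Y\) changes only \(\kappa\), so the first claim follows from Lemma~\ref{lem:kernel}(b).

Consider a round. Let \(E_-\) be the mirror image of \(E_+\) along the upper side, and put \(\cP=E_+^2\cup E_-^2\). By Lemma~\ref{lem:round}, the flow carries these bands conformally, and they stay at distance at least \(c\) from the support of \(\mu\). We indicate the width by a subscript. On the bands, \(d_W\) and \(\rho_W\) decrease with \(W\), by inclusion of strips. At distance \(y\) from the boundary, \(\rho_W=(\pi/W)/\sin(\pi y/W)\), and so
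\[
\int_{E_\pm}|\partial_W\log\rho_W|\,dA_W\le C\ell/W^3 .
\]
Keep the final ranks fixed, and put
\[
H(W)=\iint_\cP\Theta(\kappa_W)\,\rk(d_{W_1})\,dA_W\,dA_W .
\]
Only contacts contribute, since \(d_W\ge d_{W_1}\). The preceding estimate and Lemma~\ref{lem:kernel} bound the rate of increase of \(H\) by \(CN(\|\mu\|_1+\ell/W^3)\). Thus
\begin{equation}\label{eq:H}
H(W_1)\le H(\pi)+CN\ell .
\end{equation}

We claim that, after the round, the contacts outside \(\cP\) have measure at most \(C\ell\). There are three kinds.
\begin{enumerate}
\item[(i)] One point has \(0\le\re w\le\ell\) and lies in neither band. Such points have total area at most \(C\ell\).
\item[(ii)] The points lie in opposite bands. Since \(E_-\) is disjoint from \(P_+\), \eqref{eq:band} gives \(\iint_{E_+\times E_-}\kappa^2\,dA\,dA\le C\ell\).
\item[(iii)] One point has \(\re w<0\) or \(\re w>\ell\). Consider the first case, and write \(F=F_{W_1}\). In the half-plane coordinate, the point \(z\) has \(\re z=F(u)\) with \(|u|\le1\). By \eqref{eq:round}, \(\log F'\) is \(C\log W_1\)-Lipschitz on \([-e,e]\). The new welding is \(h\circ F^{-1}\). By Lemma~\ref{lem:offline}, the point is therefore tame unless \(\im z\ge cF'(u)/\log W_1\). The exceptional points have area at most
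\[
\int_{-1}^1\frac{\log W_1}{cF'(u)}\,F'(u)\,du\le C\ell .
\]
The second case is the same after inverting both half-planes and using the second function in \eqref{eq:ends}.
\end{enumerate}
This proves the claim. With \eqref{eq:H}, it gives
\[
\Psi_{\mathrm{after}}-\Psi_{\mathrm{before}}
\le CN\ell-\iint_\cP\Theta(\kappa_\pi)\bigl(\rk(d_\pi)-\rk(d_{W_1})\bigr)\,dA_\pi\,dA_\pi .
\]
The integrand is nonnegative, which proves the second assertion. If \(\cD\le\sqrt\varepsilon\,\ell\), then Proposition~\ref{prop:contacts} applies. By \eqref{eq:psi}, the integrand is at least one on the pairs it provides. The right side is then at most \(CN\ell-c_0N\ell/c_1\), which is at most \(-\ell\) for small \(c_1\).
\end{proof}

\subsection{Combining the two potentials}

\begin{theorem}[Total request length]\label{thm:lengths}
For every sequence of at most \(n\) requests,
\[
\sum\ell\le2^{O(\log^*n)}(\OPT+n).
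\]
\end{theorem}

\begin{proof}
Let \(A\) be the sum of \(\ell\) over the rounds with \(\cD>\sqrt\varepsilon\,\ell\), and let \(A'\) be the sum over the other rounds. Both \(\Psi\) and \(I\) start at zero and remain nonnegative. Proposition~\ref{prop:psi} gives
\[
A'\le CN(L_Y+A).
\]
The calibration \eqref{eq:calibration} and Theorem~\ref{thm:deficit} give
\[
12\sqrt\varepsilon\,A\le CL_Y+C\varepsilon(A+A').
\]
By \eqref{eq:parameters}, \(N\sqrt\varepsilon\) is as small as we please when \(c_1\) is small. Hence \(A\le CL_Y/\sqrt\varepsilon\), and \(A+A'\le CL_Y/\varepsilon\). The requests without a round contribute at most \(n\varepsilon^{-3}\). Now apply Lemma~\ref{lem:offline}.
\end{proof}

\section{From paths to rotations}\label{sec:rounding}

Let \(X_t\) be any path, and let \(L\) be its length. We first bound the motion of \(\infty\) as seen from frames that follow the path. We then charge rotations to that motion. Throughout, \(2^{O(\log^*L)}\) is understood to be a constant for bounded \(L\).

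\subsection{Moving frames}

A \emph{frame} at \(z\in\HH\) is a M\"obius map \(g:\D\to\HH\) with \(g(0)=z\). In this frame, write \(v_t=\omega(\phi)\partial_\phi\). Let \(\Pi_zv_t\) be the M\"obius field formed by the Fourier modes \(-1,0,1\) of \(\omega\). It depends only on \(z\). Stokes' formula gives
\begin{equation}\label{eq:modes}
\widehat\omega(-k)=-\frac i\pi\int_\D\mu_t(\zeta)\,\zeta^{k-2}\,d^2\zeta,\qquad k\ge2 .
\end{equation}
Define the \emph{strain} at \(z\) by
\[
s_t(z)=\frac1\pi\int_\D|\mu_t|\,d^2\zeta
=\frac1{4\pi}\int_\HH\frac{|\mu_t(\zeta)|\,dA(\zeta)}{\cosh^4(d(z,\zeta)/2)} .
\]
Then \(\int s_t\,dA=\|\mu_t\|_1\), and \(s_t\) changes by a bounded factor over bounded distances.

An infinitesimal M\"obius transformation shifts Fourier modes by at most one, and it preserves the M\"obius fields. So the derivative of \(\Pi_zv_t\) in \(z\) depends only on \(\widehat\omega(\pm2)\). By \eqref{eq:modes}, its size in the frame is at most \(Cs_t(z)\).

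Move every frame by \(\dot g=(\Pi_{g(0)}v_t)\circ g\). This flow has the following properties.
\begin{enumerate}
\item[(F1)] While two frames \(g,g'\) are at bounded distance, \(g'^{-1}g\) has speed at most \(Cs_t(g(0))\). This follows from the derivative bound. That bound also shows that the radial speed of a base point grows at most linearly with its distance from a fixed point, so the flow is complete.
\item[(F2)] The flow commutes with rotations of \(\D\). It preserves \(dA\), and hence the Haar measure \(dA\,d\phi\). Indeed, the divergence at the origin is a rotation-invariant linear function of finitely many modes of \(\omega\), and it vanishes on the constant mode.
\item[(F3)] For fixed \(u\in\Rhat\), the point \(p=g_t^{-1}(X_t(u))\) of the unit circle has speed at most
\[
\frac2\pi\int_\D\frac{|\mu_t(\zeta)|}{|\zeta-p|}\,d^2\zeta
\le C\int_\HH|\mu_t(\zeta)|\,e^{-d(g_t(0),\zeta)}\,dA(\zeta).
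\]
This follows by summing the modes \eqref{eq:modes}.
\end{enumerate}

We label trajectories by their initial base point \(z\). The \emph{strain of \(z\) during a time interval} is the integral of \(s_t\) along its trajectory. Let \(\theta_z(t)\) be a continuous argument of \(g_t^{-1}(\infty)\). It is defined up to an additive constant.

For \(\alpha>0\), the \emph{truncated upward variation} of a continuous function \(\theta\) on an interval \(J\) is
\[
\UV_\alpha(\theta;J)=\sup\sum_i\bigl(\theta(t_i')-\theta(t_i)-\alpha\bigr).
\]
The supremum is over finite, possibly empty, families of nonoverlapping intervals \([t_i,t_i']\subset J\). This quantity is convex and nonincreasing in \(\alpha\). For adjacent intervals,
\begin{equation}\label{eq:concat}
0\le\UV_\alpha(\theta;J\cup J')-\UV_\alpha(\theta;J)-\UV_\alpha(\theta;J')\le\alpha .
\end{equation}
By \cite{Lochowski}, \(\UV_\alpha(\theta;J)\) equals the integral over \(y\in\R\) of the number of upcrossings of \([y,y+\alpha]\). We omit \(J\) when it is the whole time interval, and put
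\[
\cU(\alpha)=\int_\HH\UV_\alpha(\theta_z)\,dA(z).
\]
By (F3), the total variation of \(\theta_z\) is at most \(CL\), and it tends to zero as \(z\) leaves compact sets. So the integrand is bounded and has compact support.

\subsection{Mass transport}

\begin{lemma}[Changing the truncation]\label{lem:transport}
For \(0<\alpha<\pi\le\beta\), we have \(\cU(\alpha)-\cU(\beta)\le C_{\alpha,\beta}L\).
\end{lemma}

\begin{proof}
By convexity we may assume \(\beta=\pi\). Let \(A_\alpha\) be the arc of angle \(\alpha\) centered at \(1\). A \emph{crossing} of \(A_\alpha\) by \(g\) is a minimal time interval in which \(g_t^{-1}(\infty)\) traverses this arc counterclockwise. Distinct crossings do not overlap. By the upcrossing formula, \(\cU(\alpha)\) is the Haar integral of the number of crossings.

Choose a compactly supported smooth probability density \(\varpi\) on the automorphism group of \(\D\), such that \(m(A_\alpha)\supset A_{3\pi/2}\) for every \(m\) in its support. For two trajectories \(g,g'\), put \(m_t=g_t'^{-1}g_t\). Give each crossing the weight \(\varpi(m_t)\), evaluated at its final time. Let \(M(g,g')\) be the total weight of the crossings of \(A_\alpha\) by \(g\). Let \(M'(g,g')\) be the total weight of the crossings of \(A_\pi\) by \(g'\). By (F2) and unimodularity,
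\[
\iint M\,dg\,dg'=\cU(\alpha),\qquad \iint M'\,dg\,dg'=\cU(\pi).
\]

Consider a crossing by \(g\) with nonzero weight, and let \(s\) be the strain of \(g\) during it. Suppose that \(s\) is below a small constant \(c_\alpha\). Then (F1) shows that \(m_t\) varies by at most \(C_\alpha s\). The interval therefore contains a crossing of \(A_\pi\) by \(g'\), and the two weights differ by at most \(C_\alpha s\). If instead \(s\ge c_\alpha\), we simply lose the weight.

In both cases, \(m_t\) stays in a fixed compact set \(\mathcal K\) while the last \(\min\{s,c_\alpha\}\) units of strain accumulate. Consequently,
\[
M(g,g')\le M'(g,g')+C_\alpha\int s_t(g_t(0))\,\mathbf 1_{\mathcal K}(m_t)\,dt .
\]
The integral of the last term over \(g\) and \(g'\) is at most \(C_\alpha L\).
\end{proof}

\subsection{Many turns}

It remains to treat frames that see \(\infty\) make many consecutive turns. We sample these turns at times on which neighboring frames nearly agree, and then apply the isoperimetric inequality at each time. For probability measures on \(\{1,\dots,T\}\), let \(d_K\) be the supremum distance between distribution functions.

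\begin{lemma}[Stable choice of a time]\label{lem:mark}
There is a map \(\Mark\) from probability measures on \(\{1,\dots,T\}\) to probability measures on the same set with the following properties. The measure \(\Mark\nu\) is supported in the convex hull of the support of \(\nu\), and
\[
\|\Mark\nu-\Mark\tilde\nu\|_{\ell^1}\le\Gamma_T\,d_K(\nu,\tilde\nu),\qquad \Gamma_T=2^{O(\log^*T)} .
\]
\end{lemma}

\begin{proof}
For \(T\le4\), take the identity. Otherwise enlarge \(T\) to \(2^m\), where \(m=\lceil\log_2T\rceil\). For \(0\le j\le m\), let \(p_j\) be the largest mass of a dyadic interval with \(2^{m-j}\) points, and put \(p_{m+1}=0\). Define a probability measure \(\nu'\) on \(\{0,\dots,m\}\) by letting \(\nu'([j,m])\) be \(6p_j-4\), truncated to \([0,1]\). The map \(\nu\mapsto\nu'\) is \(12\)-Lipschitz for \(d_K\).

Draw \(j\) from \(\Mark\nu'\). The support property gives \(p_j>2/3\) and \(p_{j+1}<5/6\). Let \(J\) be the unique dyadic interval of level \(j\) with mass \(p_j\). If \(j=m\), output its only point.

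Otherwise consider the three cuts at the ends and the middle of \(J\). Give each cut the weight \(\min\{a,1-a\}\), where \(a\) is the mass to its left. Both halves of \(J\) have mass below \(5/6\), and the complement of \(J\) has mass below \(1/3\). So some weight is at least \(1/12\). Choose a cut with probability proportional to its weight, and output the point just to its left. This point lies in the required hull.

If \(d_K(\nu,\tilde\nu)<1/6\) and the two draws give the same \(j\), then they give the same \(J\). The laws of the cuts then differ by at most \(Cd_K(\nu,\tilde\nu)\). Hence \(\Gamma_T\le12\Gamma_{m+1}+C\), which proves the bound.
\end{proof}

\begin{proposition}[Total turning]\label{prop:turning}
For each fixed \(\alpha>0\), we have \(\cU(\alpha)\le C_\alpha2^{O(\log^*L)}L\). The same bound holds with \(-\theta_z\) in place of \(\theta_z\).
\end{proposition}

\begin{proof}
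By reflection and Lemma~\ref{lem:transport}, it suffices to bound \(\cU(9)\). Define a continuous nondecreasing clock and an error term by
\[
c_z(t)=\UV_9(\theta_z;[0,t]),\qquad
e_z(J)=\UV_1(\theta_z;J)-\UV_{17}(\theta_z;J)\ge0 .
\]
Write \(e_z\) for the value on the whole time interval. Lemma~\ref{lem:transport} gives \(\int e_z\,dA\le CL\). Also \(e_z\ge8\) whenever the clock is not identically zero. By (F3), there is a grid of \(T\le CL+2\) times, containing both endpoints, such that every clock advances by at most one between consecutive grid times.

Let \(K\ge300\). For \(0\le y\le\UV_9(\theta_z)-K\), let \(\nu_{z,y}\) be the probability measure on the grid whose distribution function is \((c_z(t)-y)/K\), truncated to \([0,1]\). Put
\[
w_z=\int\Mark\nu_{z,y}\,dy .
\]
The total mass of these measures, integrated over \(z\), is at least \(\cU(9)-CKL\).

Averaging over unit balls has norm less than one on \(L^2(\HH)\). Apply this to the level sets of \(z\mapsto w_z(t)\) at each grid time, using (F2). With \(d_t\) the distance between trajectories at time \(t\), we obtain
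\begin{equation}\label{eq:isoperimetry}
\cU(9)-CKL\le C\sum_t\iint_{d_t(z,z')\le1}\bigl(w_z(t)-w_{z'}(t)\bigr)_+\,dA(z')\,dA(z).
\end{equation}

Fix \(z\). Divide time into consecutive blocks on which \(c_z\) advances by \(K^2\), with one incomplete block at the end. A complete block \(J\) is \emph{good} if \(e_z(J)\le100\) and the strain of \(z\) during \(J\) is below a small absolute constant. If \(b\) blocks have \(e_z(J)>100\), then \eqref{eq:concat} gives \(100b\le e_z+34b\). So the number of blocks that are not good, integrated over the trajectories with nonzero clock, is at most \(CL\).

Call a level \(y\) \emph{regular} if \([y-150,y+K+150]\subset c_z(J)\) for a good block \(J\). The other levels contribute at most \(C\cU(9)/K+CK^2L\) to the right side of \eqref{eq:isoperimetry}.

Let \(J\) be good, and suppose that \(z'\) comes within distance one of \(z\) during \(J\). By (F1), the relative position of their frames is nearly constant on \(J\). In particular, such \(z'\) form a set of area at most \(C\). A lift of a circle homeomorphism differs from the identity by a function of oscillation less than \(2\pi\). Hence \(\theta_{z'}-\theta_z\) has oscillation at most \(8\) on \(J\).

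For every subinterval \(J'\subset J\), both \(\UV_9(\theta_z;J')\) and \(\UV_9(\theta_{z'};J')\) therefore lie between \(\UV_{17}(\theta_z;J')\) and \(\UV_1(\theta_z;J')\). By \eqref{eq:concat}, \(e_z(J')\le134\), and the increments of the two clocks over \(J'\) differ by at most \(143\).

Let \(y_0\) be the value of \(c_{z'}-c_z\) at the start of \(J\). For every regular level \(y\) of this block, \(\Mark\nu_{z,y}\) is supported in the interior of \(J\), and
\[
d_K(\nu_{z,y},\nu_{z',y+y_0})\le143/K .
\]
At the grid times in \(J\), compare the contribution of \(y\) to \(w_z\) with the contribution of \(y+y_0\) to \(w_{z'}\). By Lemma~\ref{lem:mark}, the regular levels contribute at most \(C\Gamma_T\cU(9)/K\) to the right side of \eqref{eq:isoperimetry}. Altogether,
\[
\cU(9)\le\frac{C\Gamma_T}K\,\cU(9)+CK^2L .
\]
Take \(K\) to be a large constant multiple of \(\Gamma_T\).
\end{proof}

\subsection{Balanced trees along a path}

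\begin{theorem}[Rounding]\label{thm:rounding}
Along a path \(X_t\) of length \(L\), one can maintain a search tree on \(1,\dots,n\), online and with \(2^{O(\log^*L)}L\) rotations, such that at all times
\begin{equation}\label{eq:depth}
\operatorname{depth}(x)\le4\log\frac{X_t(n+1)-X_t(0)}{X_t(x+\frac12)-X_t(x-\frac12)} .
\end{equation}
The initial tree depends only on \(X_0\).
\end{theorem}

\begin{proof}
We maintain an infinite binary tree of subintervals of \([0,n+1)\). A node \([a,b)\), split at \(m\), has \emph{ratio} \((X_t(m)-X_t(a))/(X_t(b)-X_t(a))\). Initially all ratios equal \(1/2\). We keep them in \([1/4,3/4]\) by repairing a node when its ratio reaches an endpoint.

By symmetry, suppose that the ratio is \(1/4\). Let \(\beta\) be the ratio of the right child, and let \(\gamma\) be the ratio of that child's left child. If \(\beta\le3/5\), a single rotation creates nodes with ratios
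\[
\frac1{1+3\beta},\qquad\frac{1+3\beta}4 .
\]
If \(\beta>3/5\), a double rotation creates nodes with ratios
\[
\frac1{1+3\beta\gamma},\qquad\frac{1+3\beta\gamma}4,\qquad\frac{\beta(1-\gamma)}{1-\beta\gamma}.
\]
All these numbers lie in \([3/11,8/11]\), and the other nodes are unchanged. So the ratio of a node changes by at least \(1/44\) between its creation and its own repair. By smoothness, only finitely many initial nodes can ever need repair, so the next repair time is always defined. The bound below applies to every finite initial sequence of repairs, and therefore also shows that the process terminates.

Associate with a node the ideal triangle \(\Delta\) with vertices \(X_t(a),X_t(m),X_t(b)\). At each time these triangles have disjoint interiors. When a node is created, assign to it the trajectories in a ball of small fixed radius about the center of its triangle. In their frames, the three vertices and \(\infty\) are uniformly separated, and the ratio is a cross-ratio of these four points.

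There is therefore an absolute \(\alpha>0\) with the following property. Until one of the four points has moved by \(2\alpha\) in the frame, the points remain separated, the base point remains inside \(\Delta\), and the ratio has changed by less than \(1/44\). End the assignment at that moment, or earlier if the node is destroyed. A trajectory is assigned to at most one node at a time. If a node needs its own repair, all its assignments have ended through a motion of size \(2\alpha\).

The assignments that end through a motion of \(\infty\) have total measure at most
\[
\frac1\alpha\int\bigl(\UV_\alpha(\theta_z)+\UV_\alpha(-\theta_z)\bigr)\,dA\le2^{O(\log^*L)}L,
\]
by Proposition~\ref{prop:turning}. Now consider a vertex \(p\), in the disk coordinate of an assigned frame. The part of \(\Delta\) within Euclidean distance \(r=|\zeta-p|\) of \(p\) has Euclidean area at least \(cr^3\). Hence
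\[
\frac1{|\zeta-p|}\le C\int_\Delta\frac{d^2\xi}{|1-\bar\zeta\xi|^4}.
\]
By (F3), the speed of \(p\) is at most \(C\int_\Delta s_t\,dA\). The triangles are disjoint, so these bounds sum to at most \(C\|\mu_t\|_1\). The assignments that end through a motion of a vertex therefore have total measure at most \(CL\). This bounds the number of repairs.

Finally, restrict the infinite tree to the \(n+1\) points \(\frac12,\dots,n+\frac12\), and suppress the nodes that do not branch. Label by \(x\) the node that separates \(x-\frac12\) from \(x+\frac12\). This gives a search tree on \(1,\dots,n\). A rotation of the infinite tree induces at most one rotation of it. The \(X_t\)-length of a child is at most \(3/4\) of that of its parent, which proves \eqref{eq:depth}.
\end{proof}

\subsection{The competitive ratio}

\begin{theorem}[Near-optimal online search trees]\label{thm:main}
There is a deterministic online binary search tree algorithm on \(n\) keys whose cost, from every initial tree and on every access sequence, is at most \(2^{O(\log^*n)}(\OPT+n)\).
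\end{theorem}

\begin{proof}
Divide the \(m\) requests into epochs of \(n\) requests, the last possibly shorter. At the start of an epoch, reset \(X\), the windows and \(R\) to their initial values. Rotate into the initial tree of Theorem~\ref{thm:rounding}, which takes at most \(2n\) rotations. Serve each request in the current tree. Then perform the round of Section~\ref{sec:pinching}, if there is one, and the rotations prescribed by Theorem~\ref{thm:rounding}. None of these steps uses \(Y\) or future requests.

The interval \([x-\frac12,x+\frac12]\) contains \(J_x\), and \([0,n+1]\subset[-R,R]\). So \eqref{eq:depth} bounds the cost of an access by \(1+4\ell\). By Lemma~\ref{lem:round}, the path of an epoch has length \(L\le C\sum\ell\le e^{Cn}\), and hence \(\log^*L\le\log^*n+C\). By Theorems~\ref{thm:lengths} and~\ref{thm:rounding}, epoch \(i\) costs at most \(2^{O(\log^*n)}(\OPT_i+n)\), where \(\OPT_i\) is its own optimum. We have \(\sum_i\OPT_i\le\OPT\). There are at most \(m/n+1\) epochs, and \(m\le\OPT\). Summing proves the theorem.
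\end{proof}

\begin{remark}[The pointer model]\label{rem:pointer}
The standard device of postponing rotations (compare \cite{Wilber}) gives the same bound when all operations are made by a pointer that starts at the root. View a tree as a triangulation, so that a rotation replaces two triangles by two others. At an access, execute only those postponed rotations on which the triangles of the intended search path depend, directly or indirectly. If there are \(k\) of them, then together with the path they involve a connected subtree that contains the root and has at most \(\operatorname{depth}(x)+1+2k\) nodes. A pointer can rearrange this subtree in linear time. Each rotation is executed at most once, and the simulation is online.
\end{remark}

\section{Further questions}\label{sec:questions}

The dependence on \(n\) enters at two points: the rank of a contact in Section~\ref{sec:contacts}, and the choice of common times in Lemma~\ref{lem:mark}. The constants in the calibration, in Theorem~\ref{thm:deficit} and in Lemma~\ref{lem:transport} do not depend on \(n\). Removing both losses would give a constant competitive ratio. We do not know whether Theorem~\ref{thm:rounding} holds with \(O(L)\) rotations.

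The algorithm is explicit, but it stores a composition of power maps. We have not bounded the time or memory needed to evaluate that composition. It would be useful to obtain the same ratio with a few words of data at each node. Nothing here improves the known bounds for splay trees, since the cancellation in \eqref{eq:dI} depends on the exact form of the pinching map.

\end{document}
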